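\documentclass[11pt,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\rad}{rad}

\title[Counting by radical and by conductor]{Counting $abc$ Triples by Radical and\\ Elliptic Curves by Conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of coprime triples $a+b=c$ with $\rad(abc)\leq X$ is $CX^{2/3}+O(X^{2/3-\delta})$, with no restriction on their size. The same method counts elliptic curves over $\Q$ by conductor for eight of the fourteen nontrivial torsion groups, where the asymptotic formula was known only under a consequence of Vojta's conjecture. It also shows that Frey curves ordered by conductor have bounded average rank. Triples of very large height are controlled by a Thue--Siegel argument applied to products of many solutions.
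\end{abstract}

\maketitle

\section{Introduction}

How many elliptic curves in a given family have conductor at most $X$? Watkins \cite{Watkins} predicted the answer for the family of all curves over $\Q$. A basic obstacle to proving such predictions is that a curve of small conductor might have enormous height. The asymptotic formulas of Shankar--Shankar--Wang \cite{SSW} and Xiao \cite{Xiao} therefore restrict the Szpiro ratio, while those of Jeong--Oh--Park \cite{JOP} for all curves and of Barquero-Sanchez \cite{BS} for curves with prescribed torsion assume Vojta's conjecture or a consequence of it. For eight torsion groups we need neither kind of assumption. Write $C_n=\Z/n\Z$.

\begin{theorem}\label{thm:curves}
Let $G$ and $d$ be as in the table
\[
\begin{array}{c|ccccc}
G& C_2\times C_2& C_6,\ C_2\times C_4& C_8,\ C_2\times C_6& C_{10}& C_{12},\ C_2\times C_8\\ \hline
d&3&4&6&8&10
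\end{array}
\]
There are $c_G,\delta>0$ such that the number of isomorphism classes of elliptic curves $E/\Q$ with $E(\Q)_{\rm tors}\simeq G$ and conductor $N_E\leq X$ is $c_GX^{2/d}+O(X^{2/d-\delta})$.
\end{theorem}

The underlying problem concerns binary forms. Call $F\in\Z[x,y]$ \emph{admissible} if it is a form with nonzero discriminant, has at least three linear factors over $\Q$, and has no irreducible factor of degree greater than two. Let $\mathcal N_F(X)$ be the set of coprime pairs $P=(x,y)\in\Z^2$ with $F(P)\neq0$ and $\rad F(P)\leq X$. Let $A_F$ be the area of the region $|F|\leq1$, and let $m_p(v)$ be the Haar measure of the set of primitive $P\in\Z_p^2$ with $v_p(F(P))=v$. The next result is an analogue for the radical of Mahler's count \cite{Mahler} of the solutions of $|F(P)|\leq X$.

\begin{theorem}\label{thm:forms}
If $F$ is admissible of degree $d$, then for some $\delta>0$,
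\[
 |\mathcal N_F(X)|=c_FX^{2/d}+O(X^{2/d-\delta}),\qquad
 c_F=A_F\prod_p\sum_{v\geq0}m_p(v)\,p^{2\max(v-1,0)/d}.
\]
In particular, the number of coprime positive integers $(a,b,c)$ with $a+b=c$ and $\rad(abc)\leq X$ is $CX^{2/3}+O(X^{2/3-\delta})$, where
\[
 C=\frac{\Gamma(1/3)^2}{2\Gamma(2/3)}\prod_p\Bigl(1-\frac1p\Bigr)\Bigl(1+\frac1p+\frac3{p^{4/3}}+\frac3{p^{5/3}}\Bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:rank}
The average rank of the Frey curves $y^2=x(x-a)(x+b)$ of conductor at most $X$, taken over coprime integers $a,b$ with $ab(a+b)\neq0$, is bounded as $X\to\infty$.
\end{corollary}

All three statements rest on a tail estimate. Put $\|P\|=\max(|x|,|y|)$.

\begin{theorem}\label{thm:tail}
Let $F$ be admissible of degree $d$. For every $\kappa>0$ there is $\delta>0$ such that
\[
 \#\{P\in\mathcal N_F(X):\|P\|\geq X^{1/d+\kappa}\}\ll X^{2/d-\delta}.
\]
\end{theorem}

Thus the $abc$ inequality holds for almost all triples when they are ordered by radical. Bernert--Browning--Lichtman--Ter\"av\"ainen \cite{BBLT} order triples by height instead. They bound the number with $c\leq Y$ and $\rad(abc)<c^\lambda$ by $O(Y^{2\lambda/3-\delta})$ for $9/11<\lambda\leq2$. Theorem~\ref{thm:tail} gives such a bound for every $0<\lambda<3$, but its main point is that $\log c/\log X$ may be unbounded.

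A proof of Vojta's conjecture was announced this month \cite{OpenAI} and is still being examined; see \cite[\S1.6]{BS}. Once confirmed, it would give Theorem~\ref{thm:curves} for every nontrivial torsion group, with an explicit $\delta$, through \cite[Theorem~1.2]{BS}. It would also give the case $F=xy(x+y)$ of Theorem~\ref{thm:tail} through \cite[Lemma~2.4]{JOP}. Nothing below depends on that announcement. Our $\delta$ comes from a compactness argument and is not explicit, and we do not treat $C_2,C_3,C_4,C_5,C_7$ or $C_9$.

We quote four results. Stewart and Tijdeman \cite{ST} proved that coprime positive integers with $a+b=c$ satisfy
\begin{equation}\label{eq:ST}
 \log c\ll\rad(abc)^{15}.
\end{equation}
By de Bruijn \cite{deBruijn}, for fixed $A>0$ and $\rho\geq0$,
\begin{equation}\label{eq:dB}
 \#\{1\leq n\leq X^A:\rad n\leq X^\rho\}\leq X^{\rho+o(1)}.
\end{equation}
Let $H(E)=\max(4|a_4|^3,27a_6^2)$ for the smallest integral equation $y^2=x^3+a_4x+a_6$ of $E$. The unconditional result \cite[Theorem~1.3]{BS}, summed over the two signs of the discriminant, gives for $G,d$ as in Theorem~\ref{thm:curves} a constant $c_G>0$ with
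\begin{equation}\label{eq:BS}
 \#\bigl\{E:E(\Q)_{\rm tors}\simeq G,\ N_E\leq X,\ H(E)\leq X^{\frac{201}{200}\cdot\frac{6(d-2)}d}\bigr\}
 =c_GX^{2/d}+O(X^{2/d-1/2000}).
\end{equation}
Finally, Yu \cite{Yu} proved that the curves $E_{a,b}:y^2=x(x-a)(x+b)$, with $a,b$ coprime and $ab(a+b)\neq0$, satisfy
\begin{equation}\label{eq:Yu}
 \sum_{|a|,|b|\leq B}|\mathrm{Sel}_2(E_{a,b})|\ll B^2.
\end{equation}
We use \eqref{eq:BS} only for Theorem~\ref{thm:curves}, and \eqref{eq:Yu} only for Corollary~\ref{cor:rank}.

Throughout, $L=\log X$. For a rational number $u$, let $H(u)$ be the larger of the absolute values of its numerator and denominator. A congruence modulo $m$ between rationals includes the assertion that their denominators are prime to $m$. We often use the fact that an integer of size $X^{O(1)}$ has $O(L/\log L)$ distinct prime factors and $X^{o(1)}$ divisors.

\section{Clusters of near powers}

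We begin with a Thue--Siegel estimate. It is of the same type as the bounds of Shorey \cite{Shorey} and Bugeaud \cite{Bugeaud} for logarithms of numbers close to $1$; we prove the version we need.

\begin{lemma}[Powers of a number close to $1$]\label{lem:TS}
There is an absolute constant $C_0$ with the following property. Let $U,V,n,m$ be positive integers with $n\geq16V$ and $m\geq(n/V)^{C_0}$. Let $\xi\neq1$ and $w$ be positive rationals with $H(\xi)\leq m^U$ and $H(w)\leq m^V$. Then neither of the following holds:
\begin{enumerate}
 \item[(a)] $\xi\equiv1\pmod m$ and $\xi^n/w\equiv1\pmod{m^{64UV}}$;
 \item[(b)] $|\xi-1|\leq m^{-1}$ and $|\xi^n/w-1|\leq m^{-64UV}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=16V$, $D=16U$, $N=KD$ and $\Theta=(n/V)^N$, so that $64UV=N/4$. The $N$ integers $i+nj$ with $0\leq i<K$ and $0\leq j<D$ are distinct and less than $nD$. For $t\leq N$ we have $\binom{i+nj}t\leq(en/K)^N\leq\Theta$. By Siegel's lemma there is a nonzero polynomial
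\[
 f(z)=\sum_{i,j}c_{ij}z^{i+nj},\qquad c_{ij}\in\Z,\quad |c_{ij}|\leq(N\Theta)^3,
\]
divisible by $(z-1)^{3N/4}$. For $0\leq t\leq N/2$ put
\[
 R_t(z,y)=\sum_{i,j}c_{ij}\binom{i+nj}tz^iy^j,
 \qquad\text{so that}\qquad R_t(z,z^n)=\frac{z^tf^{(t)}(z)}{t!}.
\]
The absolute values of the coefficients of $R_t$ sum to at most $\Theta^8$. Also $H(\xi)^KH(w)^D\leq m^{N/8}$. Hence $R_t(\xi,w)$ has denominator at most $m^{N/8}$ and numerator at most $\Theta^8m^{N/8}$ in absolute value.

We claim that either (a) or (b) forces $R_t(\xi,w)=0$ when $C_0$ is large. In case (a), $R_t(z,z^n)$ is divisible by $(z-1)^{N/4}$ in $\Z[z]$. Therefore $R_t(\xi,w)\equiv R_t(\xi,\xi^n)\equiv0\pmod{m^{N/4}}$, and the numerator must vanish.

In case (b), we have $|f|\leq\Theta^8e^N$ on the circle $|z-1|=K/n$. The $s$th Taylor coefficient of $f$ at $1$ is thus at most $\Theta^{O(1)}(n/K)^s$, and it vanishes for $s<3N/4$. Summing the differentiated series gives $|R_t(\xi,\xi^n)|\leq\Theta^{O(1)}m^{-N/4}$. Moreover $|\xi^{nj}-w^j|\leq2^Dm^{VD-N/4}=2^Dm^{-3N/16}$ for $j<D$. Hence $|R_t(\xi,w)|\leq\Theta^{O(1)}m^{-3N/16}<m^{-N/8}$, which proves the claim.

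Write $f=\sum_jf_j$ with $f_j=z^{nj}\sum_ic_{ij}z^i$. The nonzero $f_j$ are linearly independent. Their Wronskian is a power of $z$ times a nonzero polynomial of degree less than $N$. Replacing one column by the derivatives of $f$ shows that the Wronskian vanishes to order at least $3N/4-D$ at $1$. By the claim, $\sum_j(w/\xi^n)^jf_j$ vanishes to order greater than $N/2$ at $\xi$, so the Wronskian vanishes there to order at least $N/2-D$. Since $N\geq16D$, these two orders sum to more than $N$, a contradiction.
\end{proof}

To apply the lemma we need two solutions whose values of $\xi$ are close, as in the cluster principle of Bombieri--Mueller--Poe \cite{BMP}. A direct pigeonhole argument costs too much, so we apply it to products of $J$ solutions.

\begin{proposition}[Cluster bound]\label{prop:cluster}
Fix a positive integer $J$ and positive constants $\alpha,\beta,\lambda,\mu$ with
\begin{equation}\label{eq:small}
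 \alpha\geq\lambda,\qquad J^2\alpha\beta\leq10^{-5}\lambda\mu.
\end{equation}
Let $X\to\infty$ and $T/L\to\infty$, and let $n=O(T/L)$ be a positive integer. Let $u_0\in\Q^\times$, and let $\cU$ be a set of numbers $u=u_0\xi^nw$, where $\xi,w$ are positive rationals with $H(\xi)\leq X^\alpha$ and $H(w)\leq e^{\beta T}$. Assume one of the following:
\begin{enumerate}
 \item[(a)] there is an integer $M\geq e^{\mu T}$ with $\rad M\leq X^\lambda$ such that every $\xi$ is a unit modulo $M$ and $u/u'\equiv1\pmod M$ for all $u,u'\in\cU$;
 \item[(b)] $|u/u'-1|\leq e^{-\mu T}$ for all $u,u'\in\cU$.
\end{enumerate}
Then $|\cU|\leq X^{2\lambda/J+o(1)}$, uniformly in $u_0$ and $M$.
\end{proposition}

\begin{proof}
Choose one representation of each $u$, and put
\[
 U=\lceil4J\alpha/\lambda\rceil\leq5J\alpha/\lambda,\qquad
 V=\lceil4J\beta T/(\lambda L)\rceil\leq5J\beta T/(\lambda L).
\]
By \eqref{eq:small}, we have $64UV\leq\mu T/(60\lambda L)$ and $\beta\leq10^{-5}\mu$. Under either hypothesis, distinct $u,u'\in\cU$ satisfy $H(u/u')\geq e^{\mu T}$. Since $2\beta<\mu$, they have distinct values of $\xi$. If $n<16V$, then
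\[
 \log H(u/u')\leq2n\alpha L+2\beta T\leq(160J\alpha\beta/\lambda+2\beta)T<\mu T,
\]
and so $|\cU|\leq1$. We may therefore assume $n\geq16V$.

In case (a) put $k=\lceil\log M/(2\lambda L)\rceil$ and $m=\prod_pp^{\lfloor v_p(M)/k\rfloor}$, as in \cite[\S5.2]{Pasten}. Then $k\geq64UV$, $m^k\mid M$, and
\[
 k^{-1}\log M-\lambda L\leq\log m\leq k^{-1}\log M.
\]
In case (b) put $m=\lceil X^\lambda\rceil$. In both cases $X^{\lambda/2}\leq m\leq X^{2\lambda}$ for large $X$.

The numbers $\xi$ have at least $|\cU|^JX^{-o(1)}$ distinct $J$-fold products; compare \cite{BKS}. Indeed, colour the primes red or blue at random. A given $\xi$ has red numerator and blue denominator with probability $X^{-o(1)}$, so some colouring makes this true for $|\cU|X^{-o(1)}$ of them. Products of these involve no cancellation, and each has $X^{o(1)}$ representations by the divisor bound.

Suppose that $|\cU|\geq X^{2\lambda/J+\varepsilon}$ for a fixed $\varepsilon>0$. In case (a), two distinct products are congruent modulo $m$. In case (b), two of them have logarithms within $1/(2m)$. Let $\xi_*=\prod_{j\leq J}\xi_j/\xi_j'\neq1$ be their quotient, and put $w_*=\prod_{j\leq J}w_j'/w_j$. Then
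\[
 H(\xi_*)\leq X^{2J\alpha}\leq m^U,\qquad H(w_*)\leq e^{2J\beta T}\leq m^V,\qquad
 \xi_*^n/w_*=\prod_{j\leq J}u_j/u_j'.
\]
The last product is $1$ modulo $M$ in case (a). In case (b) it is $1+O(e^{-\mu T})$, while $m^{64UV}\leq e^{\mu T/30}$. As $n/V$ is bounded and $m\to\infty$, this contradicts Lemma~\ref{lem:TS}.
\end{proof}

\section{Families and their factors}

Fix an admissible form $F$ and write it as a product of integral forms $F_j$ that are irreducible over $\Q$. Let $\Delta$ be the absolute value of the product of their pairwise resultants. For coprime $P$ and $i\neq j$, the integer $\gcd(F_i(P),F_j(P))$ divides $\Delta$.

A \emph{family} consists of a sequence $X\to\infty$ and, for each $X$, a number $T$ and a nonempty finite set $\cB$ of coprime pairs. We require that, uniformly for $P\in\cB$,
\[
 F(P)\neq0,\qquad \rad F(P)\leq X^{1+o(1)},\qquad \log\|P\|=(1+o(1))T.
\]
We also require the existence of the limits
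\[
 A=\lim T/L\in(0,\infty],\qquad \tau=\lim\,(\log|\cB|)/L\in[0,\infty].
\]
We call $\tau$ the \emph{exponent} of the family. Our aim is to show that $A>1/d$ implies $\tau<2/d$.

To \emph{refine} a family is to pass to a subsequence and to subsets containing a proportion $X^{-o(1)}$ of $\cB$. This changes neither $A$ nor $\tau$. By refining we can fix any datum that has $X^{o(1)}$ possible values. We can also make countably many bounded functions of $P$ converge uniformly to constants. To do so, divide the ranges of the first $\nu$ functions into intervals of length $1/\nu$, take $X$ so large that there are at most $L$ cells, keep the most popular cell, and pass to a diagonal subsequence. We may thus assume that the sign of each $F_j(P)$ is constant and that, for all $j$ and all integers $k\geq1$,
\[
 \frac{\log\rad F_j(P)}L\to\rho_j,\qquad
 \frac1T\sum_{p\leq X^{1/k}}v_p(F_j(P))\log p\to\eta_j(k),\qquad
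 \frac1L\sum_{\substack{p\leq X^{1/k}\\p\mid F(P)}}\log p\to c(k).
\]
Here $\sum_j\rho_j\leq1$, and $\eta_j(k)$ and $c(k)$ are nonincreasing in $k$. Put $\eta_j=\lim_k\eta_j(k)$. A linear factor $F_j$ is \emph{diffuse} if $\eta_j>0$ and \emph{concentrated} if $\eta_j=0$.

Write $[a]_S=\prod_{p\mid S}p^{v_p(a)}$, and $\det(P,P')=xy'-x'y$. The first lemma is a form of Mahler's device of approximation classes.

\begin{lemma}[Classes]\label{lem:classes}
Fix $\gamma>0$ and a factor $F_j$, and let $S\leq X^2$ be squarefree. Then $\cB$ splits into $X^{o(1)}$ classes, each with a positive integer $M$ satisfying $\rad M\mid S$, such that all $P,P'$ in the class satisfy
\[
 M\mid F_j(P),\qquad M\mid\det(P,P'),\qquad [F_j(P)]_S\leq e^{\gamma T}M.
\]
\end{lemma}

\begin{proof}
Let $s=O(L/\log L)$ be the number of primes dividing $S$. For each of them record the integer $\lfloor s\,v_p(F_j(P))\log p/(\gamma T)\rfloor$. These integers sum to at most $3s/\gamma$, so there are at most $2^{s+3s/\gamma}=X^{o(1)}$ records. Among the pairs with a given record let $g_p$ be the least value of $v_p(F_j(P))$, and put $M=\prod_{p\mid S}p^{g_p}$. This gives the first and third properties. Since $F$ has nonzero discriminant, $F_j$ has $O(1)$ zeros in $\mathbb P^1(\Z/p^{g_p}\Z)$. Recording the zero defined by $P$ for each $p$ costs a further factor $X^{o(1)}$ and gives the second property.
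\end{proof}

A diffuse factor supplies a large modulus with a small radical.

\begin{lemma}[Diffuse factors]\label{lem:diffuse}
Let $F_j$ be diffuse and fix $0<\sigma\leq1$. For large $X$, each $P\in\cB$ admits a squarefree $S\leq X^\sigma$ with $\log\,[F_j(P)]_S\geq\eta_j\sigma T/5$.
\end{lemma}

\begin{proof}
Take $k\geq2/\sigma$. Divide the primes $p\leq X^{1/k}$ of $F_j(P)$ into groups with product at most $X^\sigma$, all but one having product at least $X^{\sigma/2}$. There are at most $4/\sigma$ groups, and together they contribute at least $(\eta_j-o(1))T$ to $\log|F_j(P)|$.
\end{proof}

A concentrated factor is nearly a perfect power. Rounding exponents by Dirichlet's theorem in this way goes back to Bombieri \cite{Bombieri}.

\begin{lemma}[Concentrated factors]\label{lem:concentrated}
Suppose that $A=\infty$, and fix $\varepsilon>0$. After refinement there is a fixed positive integer $q$ such that, with $n=\lfloor T/(qL)\rfloor$, every concentrated factor satisfies
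\[
 |F_j(P)|=\xi^nw,\qquad \xi\leq X^{3q},\qquad H(w)\leq e^{3\varepsilon T/q}.
\]
Here $\xi$ is a positive integer whose prime factors all have $v_p(F_j(P))\geq n/2$.
\end{lemma}

\begin{proof}
Choose $k_1$ with $c(k_1)-c(k)\leq\varepsilon$ for all $k\geq k_1$. For large $X$, at most $k_1$ primes $p>X^{1/k_1}$ divide $F(P)$. By Dirichlet's theorem there is $q\leq q_0(\varepsilon,k_1,d)$ such that $q\,v_p(F_j(P))L/T$ is within $\varepsilon$ of an integer for all these $p$ and all $j$. Refine so that $q$ is constant. Then choose $k_2\geq k_1$ with $\eta_j(k_2)\leq\varepsilon/q_0$ for every concentrated factor.

For such a factor put $e_p=v_p(F_j(P))$, let $b_p$ be an integer nearest to $e_p/n$, and set $\xi=\prod p^{b_p}$. Since $b_p\leq2e_p/n$, we have $\log\xi\leq3qL$. It remains to bound $\sum_p|e_p-nb_p|\log p$.

If $p>X^{1/k_1}$, then $e_p=O(T/L)$, so $e_p/n=qe_pL/T+o(1)$. These primes contribute at most $(\varepsilon+o(1))nL$. The primes in $(X^{1/k_2},X^{1/k_1}]$ have $|e_p-nb_p|\leq n/2$ and contribute at most $(\varepsilon/2+o(1))nL$. The remaining primes have $|e_p-nb_p|\leq e_p$ and contribute at most $(\varepsilon/q_0+o(1))T$. The total is at most $3\varepsilon T/q$.
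\end{proof}

\section{The tail estimate}

In the next two lemmas $F=xy(x+y)$. We regard $P$ as a triple of pairwise coprime integers with $a_1+a_2+a_3=0$, and relabel the three factors freely.

\begin{lemma}[Polynomial height]\label{lem:bounded}
A family for $xy(x+y)$ with $1/3<A<\infty$ has $\tau<2/3$.
\end{lemma}

\begin{proof}
Suppose that $\tau\geq2/3$. By \eqref{eq:dB}, the set $\cA_i$ of values of $a_i$ has size at most $X^{\rho_i+o(1)}$. Thus $\tau\leq\rho_i+\rho_j$ whenever $i\neq j$, and this forces $\rho_1=\rho_2=\rho_3=1/3$. Let $z_{i,e}$ be the product of the primes with $v_p(a_i)=e$. Refine so that $(\log z_{i,e})/L\to\sigma_{i,e}$ for all $i,e$. Since $A$ is finite, $\sum_e\sigma_{i,e}=1/3$.

Assume first that $\sigma=\sigma_{3,e}>0$ for some $e\geq2$, after relabelling. We use Cauchy--Schwarz as in \cite[\S3]{BBLT}. Write $a_3=a'z^e$ with $z=z_{3,e}$. The set $\cA'$ of values of $a'$ has size at most $X^{1/3-\sigma+o(1)}$. Two triples with the same $(a_1,a')$ and with $z\neq\tilde z$ satisfy
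\[
 \tilde a_2-a_2=a'(z^e-\tilde z^e)\neq0.
\]
Given $a_2$ and $\tilde a_2$, the divisor bound leaves $X^{o(1)}$ choices for $a'$ and $z-\tilde z$, and these determine both triples. Hence
\[
 |\cB|^2\leq|\cA_1||\cA'|\bigl(|\cB|+|\cA_2|^2X^{o(1)}\bigr),
\]
which gives $\tau\leq2/3-\sigma/2$.

Otherwise $a_i=k_iz_{i,1}$ for each $i$, with $z_{i,1}=X^{1/3+o(1)}$ and $\rad k_i=X^{o(1)}$. By \eqref{eq:dB} we may refine so that the $k_i$ are constant. We may also assume that $|a_3|$ is largest, so that $|k_3|=X^{A-1/3+o(1)}$. Each value of $a_2$ determines $z_{1,1}$ modulo $k_3$. Therefore $\tau\leq1/3+\max(0,2/3-A)<2/3$. Both cases are contradictory.
\end{proof}

\begin{lemma}[Superpolynomial height]\label{lem:unbounded}
A family for $xy(x+y)$ with $A=\infty$ has $\tau<2/3$.
\end{lemma}

\begin{proof}
Suppose first that, after relabelling, $a_3$ is diffuse and $\sigma_0:=2/3-\rho_1-\rho_2\geq0$. We shall fix all primes of $a_1a_2$ except those whose exponents lie in a narrow window.

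Let $N$ be a large integer depending only on $\eta_3$, and put $W=\lceil7T/(NL)\rceil$. The primes with $v_p(a_1a_2)>7T/L$ have product at most $X^{2/7+o(1)}$. Every other prime of $a_1a_2$ has its exponent in one of the windows $(n-W,n]$, where $n=W,2W,\ldots,NW$. After refinement, the primes belonging to one of these windows have product $X^{\sigma_1+o(1)}$ with $\sigma_1\geq(1/3-\sigma_0)/N$. Put $\sigma=\sigma_0+\sigma_1$, so that $1/(3N)\leq\sigma\leq2/3$.

For $i=1,2$, let $\xi_i$ be the product of the primes of $a_i$ in this window, and let $S_i=(\rad a_i)/\xi_i$. Then $\xi_1\xi_2\leq X^{2\sigma}$ and $S_1S_2=X^{2/3-\sigma+o(1)}$. Lemma~\ref{lem:diffuse} gives $S_3\leq X^{\sigma/8}$ with $\log\,[a_3]_{S_3}\geq\eta_3\sigma T/40$. Fix $S_1,S_2,S_3$, and apply Lemma~\ref{lem:classes} to each $(a_i,S_i)$ with $\gamma=\sigma/N$. This produces at most $X^{2/3-7\sigma/8+o(1)}$ classes in all, each with moduli $M_1,M_2,M_3$. Within a class,
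\[
 u=\frac{a_1}{a_2}=\pm\frac{M_1}{M_2}\Bigl(\frac{\xi_1}{\xi_2}\Bigr)^nw,\qquad
 \log H(w)\leq2\sigma LW+2\gamma T\leq\frac{18\sigma T}N.
\]
Also $u\equiv-1\pmod{M_3}$, and $\log M_3\geq\eta_3\sigma T/50$ when $N$ is large. Apply Proposition~\ref{prop:cluster}(a) with
\[
 J=1,\qquad\alpha=2\sigma,\qquad\beta=\frac{18\sigma}N,\qquad\lambda=\frac\sigma8,\qquad\mu=\frac{\eta_3\sigma}{50}.
\]
Both sides of the second inequality in \eqref{eq:small} are proportional to $\sigma^2$, so it holds once $N$ is large in terms of $\eta_3$ alone. Since $u$ determines the triple up to sign, each class has at most $X^{\sigma/4+o(1)}$ members. Hence $\tau\leq2/3-5\sigma/8$.

Suppose now that no such labelling exists. Label the factors so that $\rho_3$ is largest. Then $\rho_1+\rho_2\leq2/3$, so $a_3$ is concentrated. By refinement we may assume that $|a_1|\geq|a_2|$, and hence $\log|a_1|=(1+o(1))T$. Fix $J$, and apply Lemma~\ref{lem:concentrated} with $\varepsilon$ small in terms of $J$. Fix $S_1=\rad a_1$ and apply Lemma~\ref{lem:classes} to $(a_1,S_1)$ with $\gamma=1/3$. In each class, $u=a_3/a_2$ is congruent to $-1$ modulo an integer $M\geq e^{T/2}$ that divides $a_1$.

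If $\rho_1+\rho_2<2/3$, fix $S_2=\rad a_2$ as well, and apply Lemma~\ref{lem:classes} to $(a_2,S_2)$ with $\gamma=\varepsilon/q$. Then $a_2$ is a constant of the class times a positive integer at most $e^{\varepsilon T/q}$. If instead $\rho_1+\rho_2=2/3$, then every $\rho_i$ equals $1/3$. In that case $a_2$ is also concentrated, and we fix nothing further. In both situations $u=u_0\xi^nw$ satisfies the hypotheses of Proposition~\ref{prop:cluster}(a) with
\begin{equation}\label{eq:params}
 \alpha=3q,\qquad\beta=6\varepsilon/q,\qquad\lambda=2,\qquad\mu=1/3.
\end{equation}
Indeed $\alpha\beta=18\varepsilon$ does not depend on $q$, so \eqref{eq:small} holds. Each class has at most $X^{4/J+o(1)}$ members. Letting $J\to\infty$ gives $\tau\leq\rho_1+\rho_2$ in the first situation and $\tau\leq1/3$ in the second.
\end{proof}

We return to a general admissible form.

\begin{lemma}[Quadratic factors]\label{lem:quadratic}
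If $Q=F_i$ is a quadratic factor of $F$, then every family has $\tau\leq\rho_i$.
\end{lemma}

\begin{proof}
If $A<\infty$, then $Q$ takes at most $X^{\rho_i+o(1)}$ values on $\cB$ by \eqref{eq:dB}. An irreducible binary quadratic form represents a nonzero integer $X^{o(1)}$ times in a box of side $X^{O(1)}$, so the assertion follows. Assume from now on that $A=\infty$, and let $\theta,\theta'$ be the roots of $Q(z,1)$.

Suppose that some linear factor $F_j$ is diffuse. Let $0<\sigma\leq1$ and $\gamma=\eta_j\sigma/20$. Fix $\rad Q(P)$ and the integer $S$ from Lemma~\ref{lem:diffuse}. Apply Lemma~\ref{lem:classes} to $(Q,\rad Q(P))$ and to $(F_j,S)$. The numbers $\log|x-\theta y|$ and $\log|x-\theta'y|$ lie in $[-2T,2T]$; confine each to an interval of length $\gamma T$. There are at most $X^{\rho_i+\sigma+o(1)}$ classes. For $P,P'$ in one class, the identity
\[
 (\theta-\theta')\det(P,P')=(x-\theta y)(x'-\theta'y')-(x-\theta'y)(x'-\theta y')
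\]
gives $\det(P,P')\ll|Q(P)|e^{\gamma T}$. On the other hand, $\det(P,P')$ is divisible by the least common multiple of the two moduli, which is at least $\Delta^{-1}|Q(P)|e^{2\gamma T}$. Thus $P'=\pm P$. Letting $\sigma\to0$ gives $\tau\leq\rho_i$.

Otherwise there are two concentrated linear factors $\ell_1,\ell_2$. Put $u=\ell_1(P)/\ell_2(P)$, which determines $P$ up to sign. Fix $J$ and apply Lemma~\ref{lem:concentrated} with $\varepsilon$ small in terms of $J$. Then $u=\pm\xi^nw$, with $\alpha$ and $\beta$ as in \eqref{eq:params}. After refinement, either $|Q(P)|<\|P\|$ throughout $\cB$, or $|Q(P)|\geq\|P\|$ throughout $\cB$.

In the first case we may refine so that $x-\theta y=O(1)$ for a fixed root $\theta$. Then
\[
 u=\frac{\ell_1(\theta,1)}{\ell_2(\theta,1)}\bigl(1+O(\|P\|^{-1})\bigr),
\]
and Proposition~\ref{prop:cluster}(b), with the parameters \eqref{eq:params}, gives $\tau\leq4/J$.

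In the second case fix $\rad Q(P)$ and apply Lemma~\ref{lem:classes} with $\gamma=1/3$. In a class with modulus $M$, put $M'=M/\gcd(M,\Delta^2)$, so that $M'\geq e^{T/3}$. If $p\mid M'$, then $v_p(Q(P))>v_p(\Delta)$, and hence $v_p(\ell_1(P)),v_p(\ell_2(P))\leq v_p(\Delta)<n/2$. So $\xi$ is a unit modulo $M'$. Furthermore, $u/u'-1$ is a fixed integer multiple of $\det(P,P')/(\ell_2(P)\ell_1(P'))$, whence $u/u'\equiv1\pmod{M'}$. Proposition~\ref{prop:cluster}(a) gives $\tau\leq\rho_i+4/J$. As $J$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Any three linear factors of $F$ satisfy a relation $c_1\ell_1+c_2\ell_2+c_3\ell_3=0$ with nonzero integer coefficients. Dividing its terms at $P$ by their bounded greatest common divisor gives a coprime triple of size $\asymp\|P\|$, which determines $P$ up to sign. By \eqref{eq:ST}, $\log\|P\|\leq X^{O(1)}$ on $\mathcal N_F(X)$. The values of $\log\|P\|$ in question are therefore covered by $O(L^2)$ intervals $[T,(1+1/L)T]$. If the theorem failed, we would obtain a family with $A\geq1/d+\kappa$ and $\tau\geq2/d$.

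By Lemma~\ref{lem:quadratic}, every quadratic factor has $\rho_j\geq2/d$. If there are $r$ linear factors, their values of $\rho_j$ thus sum to at most $r/d$, and the three smallest sum to at most $3/d$. The triples attached to these three factors form a family for $xy(x+y)$ with $X^{3/d}$ in place of $X$. Its parameters are $dA/3>1/3$ and $d\tau/3\geq2/3$. This contradicts Lemma~\ref{lem:bounded} or Lemma~\ref{lem:unbounded}.
\end{proof}

\section{The asymptotic formulas}

The pairs of moderate height are counted by a squarefree sieve; compare \cite[\S4]{JOP}.

\begin{proposition}[Pairs in a box]\label{prop:box}
Let $F$ be admissible of degree $d$ and put $\kappa=1/(100d^2)$. There is $\delta>0$ such that, uniformly for $X^{1/d}\leq B\leq X^{1/d+\kappa}$,
\[
 \#\{P\in\mathcal N_F(X):\|P\|\leq B\}=c_FX^{2/d}+O\bigl(X^{2/d}(X^{1/d}/B)^{1/10}+X^{2/d-\delta}\bigr).
\]
\end{proposition}

\begin{proof}
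Let $k$ be powerful, put $k^*=k/\rad k$, and let $t$ be squarefree and prime to $k$. Let $\Omega(k,t)$ be the set of $P\in\Z^2$ such that $t^2\mid F(P)$ and, for each $p\mid k$, the pair $P$ is primitive at $p$ with $v_p(F(P))=v_p(k)$. If $P$ is not primitive at $p$, then $p^2\mid F(P)$. Inclusion--exclusion therefore expresses the required number as
\begin{equation}\label{eq:sieve}
 \sum_{k,t}\mu(t)\,\#\{P\in\Omega(k,t):\|P\|\leq B,\ 0<|F(P)|\leq Xk^*\},
\end{equation}
where $\mu$ is now the M\"obius function.

Put $Z=X^{1/(10d)}$. Each $P$ occurs in $X^{o(1)}$ terms, and it occurs in a term with $kt^2>Z$ only if the powerful part of $F(P)$ exceeds $Z$. Let $g=\gcd(x,y)$. A prime dividing two of the $F_j(P)$ divides $\Delta g$. Hence either $g\gg Z^{1/(2d)}$, or some $F_j(P)$ has powerful part at least $Z^{1/(2d)}$. The first alternative holds for $O(B^2Z^{-1/(2d)})$ pairs. For the second, there are $O(B^{\deg F_j}Z^{-1/(4d)})$ possible values of $F_j(P)$, each taken at most $B^{2-\deg F_j+o(1)}$ times. So the terms with $kt^2>Z$ contribute at most $B^{2+o(1)}Z^{-1/(4d)}\ll X^{2/d-\delta}$.

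The set $\Omega(k,t)$ is a union of residue classes modulo $(kt)^2$; let $\omega(k,t)$ be its density. In each class we may replace the number of points by the corresponding area, with error $O(B)$. For $kt^2\leq Z$ these errors total $O(BZ^5)$, which is also $O(X^{2/d-\delta})$. Because $F$ has simple roots, the part of the region $|F|\leq Y$ outside the box has area $O(\min(Y^{2/d},YB^{2-d}))$. The part inside thus has area
\[
 A_FY^{2/d}\bigl(1+O((Y^{1/d}/B)^{1/10})\bigr).
\]

By Hensel's lemma, $m_p(v)\ll p^{-v}$, and the condition $p^2\mid F(P)$ has density $O(p^{-2})$. Consequently
\[
 \sum_{k,t}\omega(k,t)(k^*)^{2/3}(kt^2)^{1/10}=\prod_p\bigl(1+O(p^{-17/15})\bigr)<\infty.
\]
This bounds the sum of the errors in the areas by $O(X^{2/d}(X^{1/d}/B)^{1/10})$. It also allows us to restore the terms $kt^2>Z$ to the main term, at a cost of $O(X^{2/d}Z^{-1/10})$. Finally, $A_F\sum_{k,t}\mu(t)\omega(k,t)(k^*)^{2/d}=c_F$ by multiplicativity.
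\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Combine Theorem~\ref{thm:tail} with Proposition~\ref{prop:box} at $B=X^{1/d+\kappa}$. For $F=xy(x+y)$, the six sectors bounded by $F=0$ contribute equally. The positive sector of $|F|\leq1$ has area $\frac12\int_0^1(t(1-t))^{-2/3}\,dt$. Also $m_p(0)=(1-1/p)(1-2/p)$, and $m_p(v)=3(1-1/p)^2p^{-v}$ for $v\geq1$. Summing the geometric series gives the stated value of $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Take $F=xy(x+y)$. The conductor of $E_{a,b}$ is $\asymp\rad F(a,b)$. By Theorem~\ref{thm:forms}, it therefore suffices to show that the ranks $r$ sum to $O(X^{2/3})$ over $\mathcal N_F(X)$.

Let $\delta_1>0$ be small. By Theorem~\ref{thm:tail}, the number of pairs with $\|P\|>X^{1/3+\delta_1}$ is $O(X^{2/3-\delta})$ for some $\delta>0$. Each has $r\ll L$ by $2$-descent, so these pairs are negligible. Sort the others by the least $i\geq0$ with $\|P\|\leq2^iX^{1/3}$. By Theorem~\ref{thm:forms} and Proposition~\ref{prop:box}, there are $O(2^{-i/10}X^{2/3})$ pairs with a given $i$, provided $\delta_1$ is small enough. Now $r\leq3i+2^{r-3i}$ and $2^r\leq|\mathrm{Sel}_2(E_{a,b})|$. By \eqref{eq:Yu}, the ranks of these pairs sum to $O((i2^{-i/10}+2^{-i})X^{2/3})$. This is summable over $i$.
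\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
By \eqref{eq:BS}, we need only show that $O(X^{2/d-\delta})$ curves with torsion $G$ and conductor at most $X$ have
\begin{equation}\label{eq:high}
 H(E)>X^{\frac{201}{200}\cdot\frac{6(d-2)}d}.
\end{equation}

Suppose first that $G\neq C_2\times C_2$. The universal curve with this torsion structure lies over $\mathbb P^1_\Q$ and has $d$ singular fibres, all multiplicative; equations are in \cite[Table~3]{Kubert}. Every curve in question therefore has a model $y^2=x^3+f(s,t)x+g(s,t)$ with $s,t$ coprime, where $f,g$ are fixed integral forms of degrees $2(d-2)$ and $3(d-2)$. In suitable coordinates, the poles of the $j$-invariant are the zeros of the following form $F$:
\[
\begin{array}{l|l}
C_2\times C_4& st(s-t)(s+t)\\
C_6& st(s+t)(9s+t)\\
C_2\times C_6& t(s-t)(s-3t)(s+3t)(s-5t)(s-9t)\\
C_8& st(s-t)(2s-t)(8s^2-8st+t^2)\\
C_{10}& st(s-t)(2s-t)(4s^2-2st-t^2)(s^2-3st+t^2)\\
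C_{12}& st(s-t)(2s-t)(2s^2-2st+t^2)(3s^2-3st+t^2)(6s^2-6st+t^2)\\
C_2\times C_8& st(2s+t)(4s+t)(8s^2-t^2)(8s^2+4st+t^2)(8s^2+8st+t^2)
\end{array}
\]
Each is admissible of degree $d$. Outside a fixed finite set of primes, $p\mid F(s,t)$ implies $v_p(j(E))<0$ and hence $p\mid N_E$. Thus $\rad F(s,t)\ll X$. Since $H(E)\ll\|(s,t)\|^{6(d-2)}$, condition \eqref{eq:high} gives $\|(s,t)\|\gg X^{201/(200d)}$. Theorem~\ref{thm:tail} now applies.

For $G=C_2\times C_2$, write $E$ as $y^2=x(x-Da)(x+Db)$ with $a,b$ coprime and $D\geq1$ squarefree. Put $R=\rad(ab(a+b))$, $D_1=\gcd(D,R)$ and $D_2=D/D_1$. The reduction is bad at the odd primes of $R$ and additive at the odd primes of $D$, so $RD_1D_2^2\ll X$. Condition \eqref{eq:high} gives $D\|(a,b)\|\gg X^{1/3+1/600}$.

Let $\delta_0$ be the saving in Theorem~\ref{thm:tail} for $F=xy(x+y)$ and $\kappa=1/1200$, and put $\delta_1=\min(\delta_0/2,1/2000)$. The curves with $D\leq X^{\delta_1}$ number $O(X^{2/3-\delta_0/2})$. For the others, restrict to dyadic ranges $D_1\asymp Y_1$ and $D_2\asymp Y_2$, where $Y_1Y_2\gg X^{\delta_1}$. Theorem~\ref{thm:forms} leaves $O((X/(Y_1Y_2^2))^{2/3})$ choices for $(a,b)$. There are then $X^{o(1)}$ choices for the divisor $D_1$ of $R$, and $O(Y_2)$ choices for $D_2$. The product is at most $X^{2/3+o(1)}(Y_1Y_2)^{-1/3}\leq X^{2/3-\delta_1/3+o(1)}$. Summing over the $O(L^2)$ ranges completes the proof.
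\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} A. Barquero-Sanchez, \emph{Counting elliptic curves over $\Q$ with prescribed torsion by discriminant and conductor}, arXiv:2612.47143.

\bibitem{BBLT} C. Bernert, T. Browning, J. D. Lichtman and J. Ter\"av\"ainen, \emph{Bounds on the exceptional set in the $abc$ conjecture}, arXiv:2410.12234.

\bibitem{Bombieri} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{20} (1993), 61--89.

\bibitem{BMP} E. Bombieri, J. Mueller and M. Poe, \emph{The unit equation and the cluster principle}, Acta Arith. \textbf{79} (1997), 361--389.

\bibitem{BKS} J. Bourgain, S. V. Konyagin and I. E. Shparlinski, \emph{Product sets of rationals, multiplicative translates of subgroups in residue rings, and fixed points of the discrete logarithm}, Int. Math. Res. Not. (2008), rnn090.

\bibitem{deBruijn} N. G. de Bruijn, \emph{On the number of integers $\leq x$ whose prime factors divide $n$}, Illinois J. Math. \textbf{6} (1962), 137--141.

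\bibitem{Bugeaud} Y. Bugeaud, \emph{Linear forms in two $m$-adic logarithms and applications to Diophantine problems}, Compositio Math. \textbf{132} (2002), 137--158.

\bibitem{JOP} K. Jeong, G. Oh and J. Park, \emph{Counting elliptic curves over $\Q$ by conductor}, arXiv:2612.24983.

\bibitem{Kubert} D. S. Kubert, \emph{Universal bounds on the torsion of elliptic curves}, Proc. London Math. Soc. (3) \textbf{33} (1976), 193--237.

\bibitem{Mahler} K. Mahler, \emph{Zur Approximation algebraischer Zahlen III}, Acta Math. \textbf{62} (1933), 91--166.

\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem{Pasten} H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284.

\bibitem{SSW} A. N. Shankar, A. Shankar and X. Wang, \emph{Large families of elliptic curves ordered by conductor}, Compos. Math. \textbf{157} (2021), 1538--1583.

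\bibitem{Shorey} T. N. Shorey, \emph{Linear forms in the logarithms of algebraic numbers with small coefficients I}, J. Indian Math. Soc. \textbf{38} (1974), 271--284.

\bibitem{ST} C. L. Stewart and R. Tijdeman, \emph{On the Oesterl\'e--Masser conjecture}, Monatsh. Math. \textbf{102} (1986), 251--257.

\bibitem{Watkins} M. Watkins, \emph{Some heuristics about elliptic curves}, Experiment. Math. \textbf{17} (2008), 105--125.

\bibitem{Xiao} S. Y. Xiao, \emph{Elliptic curves with a rational $2$-torsion point ordered by conductor and the boundedness of average rank}, arXiv:2303.16476.

\bibitem{Yu} G. Yu, \emph{Average size of $2$-Selmer groups of elliptic curves, I}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1563--1584.

\end{thebibliography}

\end{document}
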